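# Higher cohomology and the Livšic theorem for higher-rank abelian actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A. and S. Katok conjectured that the smooth cohomology of a standard partially hyperbolic action of $\mathbb R^k$ or $\mathbb Z^k$ trivializes below degree $k$, and is detected by closed orbits in degree $k$. We prove the first statement for all exponentially mixing algebraic actions, including all Weyl chamber flows of irreducible lattices. The proof gives a homotopy formula that loses arbitrarily few derivatives, and it identifies the top-degree coboundaries as the functions of zero variance. We then prove the second statement for large classes of Weyl chamber flows. These include the flows of all cocompact lattices in $\mathrm{Sp}(2n,\mathbb R)$ and in $\mathrm{SO}(p,q)$ with $p+q$ odd, and of families of cocompact lattices in $\mathrm{SL}(n,\mathbb R)$ and $\mathrm{SO}(N,1)^k$.

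## 1. Introduction

Let $\mathfrak a\cong\mathbb R^k$ act on a manifold, with generators $X_1,\dots,X_k$ and dual basis $e^1,\dots,e^k$. The smooth cohomology of the action is that of the complex
$$\Omega^n=C^\infty\otimes\Lambda^n\mathfrak a^*,\qquad d=\sum_i X_i\otimes (e^i\wedge\,\cdot\,).$$
For $\mathbb Z^k$ one uses group cohomology with coefficients in $C^\infty$. We say that $H^n$ *trivializes* if every $n$-cocycle is cohomologous to a constant one. A $k$-cocycle is a single function $f$, and it is a coboundary if $f=\sum X_ig_i$ with smooth $g_i$.

**Conjecture** (Katok–Katok [KK1]; see [R1, R2]). *For a standard partially hyperbolic action of $\mathbb R^k$ or $\mathbb Z^k$, $k\ge2$:*

* (I) *$H^n$ trivializes for $1\le n\le k-1$.*
* (II) *(Livšic property.) A smooth function with zero integral over every compact orbit is a coboundary.*

### Previous results

For transitive Anosov flows, (II) is the theorem of Livšic [Li], with smoothness due to de la Llave, Marco and Moriyón [LMM]. Katok and Spatzier [KS1, KS2] proved (I) for $n=1$. Katok and Katok [KK1, KK2] proved (I) and (II) for toral automorphisms.

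Ramírez proved (I) for the Weyl chamber flows of products of copies of $\mathrm{SL}(2,\mathbb R)$ [R1] and of groups $\mathrm{SO}^\circ(N,1)$ [R2]. For these flows he also showed that invariant distributions are the only obstructions in top degree. His estimates need about $2^ks$ derivatives of the data to control $s$ derivatives of the solution.

To my knowledge, (I) was not known in degrees $n\geq2$ for the Weyl chamber flow of any simple group, and (II) was not known for any irreducible Weyl chamber flow of higher rank.

### New results

Let $(\pi,\mathcal H)$ be a unitary representation of a Lie group $L$ with Lie algebra $\mathfrak l$. Put $\Delta=-\sum Y_j^2$ for a basis $(Y_j)$ of $\mathfrak l$. Let $W^s$ be the Sobolev space with norm $\|v\|_s=\|(1+\Delta)^{s/2}v\|$, and let $V=\bigcap_s W^s$ be the space of smooth vectors.

Let $\mathfrak a\subset\mathfrak l$ be an abelian subalgebra of dimension $k\geq1$. Write $U_a=\pi(\exp a)$ and $\Omega^n=V\otimes\Lambda^n\mathfrak a^*$. We assume *exponential mixing*: for some $C,\delta,r>0$,
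$$|\langle U_au,v\rangle|\le Ce^{-\delta|a|}\|u\|_r\|v\|_r\qquad(u,v\in V,\ a\in\mathfrak a).\tag{EM}$$
The *variance* of $f\in V$ is $\sigma^2(f)=\int_{\mathfrak a}\langle U_af,f\rangle\,da$.

**Theorem A.** *Assume (EM). There are linear maps $h:\Omega^n\to\Omega^{n-1}$ and $\mathcal P:\Omega^k\to\Omega^k$, bounded from $W^{s+\varepsilon}$ to $W^s$ for all $s\ge0$ and $\varepsilon>0$, such that*
$$dh+hd=1\ \text{ on }\Omega^n\ \ (n<k),\qquad dh=1-\mathcal P\ \text{ on }\Omega^k.$$
*In particular $H^n(\mathfrak a,V)=0$ for $n<k$. For $f\in V\cong\Omega^k$ the following are equivalent:*

1. *$f=\sum X_ig_i$ with $g_i\in V$;*
2. *every $\mathfrak a$-invariant distribution annihilates $f$;*
3. *$\sigma^2(f)=0$;*
4. *$\mathcal Pf=0$.*

We apply this to the three standard families of actions. Let $G$ be a connected semisimple Lie group with finite centre and no compact factors. Let $\Gamma$ be an irreducible lattice and $A$ a maximal connected split abelian subgroup.

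* **(S1)** A closed subgroup $\mathbb R^k$ or $\mathbb Z^k$ of $A$ acts on $\Gamma\backslash G$.
* **(S2)** $\mathbb Z^k$ acts by automorphisms of a compact nilmanifold, and every nonzero element is ergodic.
* **(S3)** (Twisted examples.) A subgroup as in (S1) acts on $(\Gamma\ltimes\mathbb Z^N)\backslash((G\times C)\ltimes\mathbb R^N)/C$. Here $C$ is compact, $G\times C$ acts linearly on $\mathbb R^N$, and $\Gamma$ is lifted to $G\times C$ so as to preserve $\mathbb Z^N$. For each simple factor $G_i$, the span of $\mathfrak g_i\mathbb R^N$ is assumed dense modulo $\mathbb Z^N$.

We also include suspensions of the $\mathbb Z^k$-actions, and quotients by compact groups of affine maps normalized by the action. The *Weyl chamber flow* is the action of $A$ on $\Gamma\backslash G/M$, where $M$ is the compact part of the centralizer of $A$. On noncompact spaces, "smooth" means a smooth vector of $L^2$, as in [R2].

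**Corollary B.** *Statement (I) holds for all these actions. A smooth function is a top-degree coboundary if and only if its mean and its variance vanish.*

For $\mathbb Z^k$ the variance is a sum instead of an integral. For a suspension, the top-degree criterion is applied to the corresponding $\mathbb Z^k$-cocycle.

**Theorem C.** *The action of $A$ on the compact space $\Gamma\backslash G$ has the Livšic property in each of the following cases. Hence both (I) and (II) hold for the corresponding Weyl chamber flows.*

* (a) *$G$ is linear of real rank at least 2, $\mathfrak g\otimes\mathbb C$ is simple of type $B_n$, $C_n$, $E_7$, $E_8$, $F_4$ or $G_2$, and $\Gamma$ is any cocompact lattice.*
* (b) *$G=\mathrm{SO}^\circ(N,1)^k$ with $N\ge2$, and $\Gamma$ is a congruence subgroup of $\mathrm{SO}(\mathsf q)$, intersected with $G$. Here $\mathsf q$ is an anisotropic quadratic form over a totally real field, of signature $(N,1)$ at $k$ real places and definite at the others.*
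* (c) *$G=\mathrm{SL}(n,\mathbb R)$, and $\Gamma$ is a congruence subgroup of the special unitary group of a Hermitian form in $n$ variables over $E/F$. Here $F\neq\mathbb Q$ is totally real, the quadratic extension $E$ splits at exactly one real place, and the form is definite at the others.*

The proof of (a) also covers all cocompact lattices in $\mathrm{SU}(p,q)$, $p,q\geq2$, defined by Hermitian forms over CM fields. Only part (c) uses the preprint [ELMW].

I do not prove (II) in general. It remains open, for example, for the lattices in $\mathrm{SL}(3,\mathbb R)$ that come from cubic division algebras. Nor do I treat the semigroup and low-regularity versions of the conjecture.

### Method

Integrating a form over a cone in $\mathfrak a$ gives a distribution whose singularities lie in a known subspace of $\mathfrak l^*$. For a given covector, the cones that produce no singularity there form either a sphere or a contractible complex. So the cone integrals can be glued microlocally, with an obstruction only in degree $k$. The variance criterion then lets us prove (II) by passing to the limit along equidistributing orbits of smaller groups.

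Lemma 1 below is a microlocal form of the regularity argument of [KS1, KS2]. For $k=1$ our argument is close to that of Guillarmou [Gu]. Koszul complexes of Anosov actions were studied microlocally, on anisotropic spaces, in [GGHW]. The gluing follows the pattern of Weil's proof of the de Rham theorem.

## 2. Proof of Theorem A

### 2.1. Pseudodifferential operators

Let $\Psi^m$ be the space of compactly supported distributions on $L$ that act in the right regular representation as pseudodifferential operators of order $m$. Modulo $\Psi^{-\infty}=C_c^\infty(L)$, such a distribution is supported near the identity, and its Fourier transform in exponential coordinates is a symbol of order $m$ on $\mathfrak l^*$. By left invariance, the microsupport $\mathrm{WF}(P)$ is a closed cone in $\mathfrak l^*\setminus0$.

We use the following standard facts ([Hö, §18.1]; see [NV, Part I] for the calculus in a unitary representation).

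* **(P1)** $\mathfrak l\subset\Psi^1$, $\Psi^m\Psi^{m'}\subset\Psi^{m+m'}$ and $[\mathfrak l,\Psi^0]\subset\Psi^0$. Also $\mathrm{WF}(PQ)\subset \mathrm{WF}(P)\cap \mathrm{WF}(Q)$, and $\mathrm{WF}(P)=\emptyset$ exactly when $P\in\Psi^{-\infty}$.
* **(P2)** For a finite cover of $\mathfrak l^*\setminus 0$ by open cones $O_i$, one can write $1=\sum Q_i$ with $Q_i\in\Psi^0$ and $\mathrm{WF}(Q_i)\subset O_i$.
* **(P3)** If $P\in\Psi^0$ and $D\in\Psi^m$ is elliptic on $\mathrm{WF}(P)$, then $P=QD+R$ with $Q\in\Psi^{-m}$ and $R\in\Psi^{-\infty}$.
* **(P4)** Acting through $\pi$, elements of $\Psi^m$ are bounded $W^s\to W^{s-m}$ for all real $s$.

We need (P4) for even integers $m$. To see why it holds in every unitary representation, take first $P\in\Psi^0$. Hörmander's square-root argument gives a convolution identity $C-P^*P=Q^*Q+R$ with $R\in C_c^\infty(L)$, so $\pi(P)$ is bounded on $\mathcal H$. The other cases follow by composing with powers of $1+\Delta$ and their parametrices, and interpolating.

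Interpolating (EM) with unitarity shows that for **every** $r>0$ there is $\delta_r>0$ with
$$\|U_av\|_{-r}\ll e^{-\delta_r|a|}\|v\|_r.\tag{1}$$

### 2.2. Integrals over cones

Decompose $\mathfrak l=\bigoplus_{\chi\in\mathfrak a^*}\mathfrak l_\chi$ according to the real parts of the joint eigenvalues of $\mathrm{ad}\,\mathfrak a$. Then
$$\|\mathrm{Ad}(\exp a)|_{\mathfrak l_\chi}\|\ll(1+|a|)^{\dim\mathfrak l}e^{\chi(a)}.$$

Subdivide $\mathfrak a$ into a finite simplicial fan such that none of these $\chi$ changes sign on any cone. This gives a triangulation $\Sigma$ of the unit sphere $S^{k-1}$. We identify a simplex with its closed cone, and we include the empty simplex, whose cone is $\{0\}$. For $\tau\in\Sigma$ put
$$\mathfrak p_\tau=\bigoplus_{\chi\ge0\text{ on }\tau}\mathfrak l_\chi,\qquad \Psi_\tau=\{P\in\Psi^0:\mathrm{WF}(P)\cap\mathfrak p_\tau^\perp=\emptyset\}.$$
Then $\Psi_\emptyset=\Psi^0$, and $\Psi_\tau\subset\Psi_{\tau'}$ when $\tau'$ is a face of $\tau$. Each $\Psi_\tau$ is stable under commutators with $\mathfrak a$.

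**Lemma 1.** *Let $P\in\Psi_\tau$, $s\ge0$ and $\varepsilon>0$. There is $\delta'>0$ such that $\|PU_av\|_s\ll e^{-\delta'|a|}\|v\|_{s+\varepsilon}$ for all $a$ in the cone $\tau$.*

*Proof.* Put $r=\varepsilon/2$, take $N\ge1$, and let $(Y_j)$ be a basis of $\mathfrak p_\tau$. The operator $D=\sum Y_j^{2N}$ is elliptic off $\mathfrak p_\tau^\perp$. By (P3) and (P4),
$$\|PU_av\|_{2N-r}\ll\|DU_av\|_{-r}+\|U_av\|_{-r}.$$
Now $DU_a=U_a\sum_j(\mathrm{Ad}(\exp(-a))Y_j)^{2N}$. For $a\in\tau$, the norm of $\mathrm{Ad}(\exp(-a))$ on $\mathfrak p_\tau$ grows at most polynomially. So (1) gives
$$\|PU_av\|_{2N-r}\ll e^{-\delta_r|a|/2}\|v\|_{2N+r}.$$
For $N=0$ this bound follows directly from (1) and (P4). Interpolation proves the lemma. ∎

For an oriented simplex $\tau=(v_1,\dots,v_m)$ define
$$R_\tau=\int_{[0,\infty)^m}U_{t_1v_1+\dots+t_mv_m}\,dt,\qquad I_\tau=(-1)^m\iota_{v_1}\cdots\iota_{v_m}R_\tau,\qquad I_\emptyset=1,$$
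where $\iota_v$ is contraction on $\Lambda\mathfrak a^*$. By (1), $R_\tau$ maps $V$ to $W^{-r}$.

Brackets of operators on forms will be graded commutators. Let $X_v$ denote the action of $v\in\mathfrak a$. Then $[d,\iota_v]=X_v$ and $X_{v_i}R_\tau=-R_{\tau\setminus v_i}$. Therefore
$$[d,I_\tau]=\sum_i(-1)^{i-1}I_{\tau\setminus v_i}=I_{\partial\tau}.\tag{2}$$
By Lemma 1,
$$PI_\tau:W^{s+\varepsilon}\to W^s\ \text{ is bounded whenever }P\in\Psi_\tau.\tag{3}$$

Let $[\Sigma]$ be the fundamental cycle, and put $\Pi f=\int_{\mathfrak a}U_af\,da\in W^{-r}$. The operator $I_{[\Sigma]}$ lowers degree by $k$, so it vanishes on $\Omega^n$ for $n<k$. On $\Omega^k$ the contractions supply the Jacobian of $t\mapsto\sum t_iv_i$. Hence
$$I_{[\Sigma]}(f\,e^1\wedge\dots\wedge e^k)=\pm\Pi f.\tag{4}$$

### 2.3. An exact complex

Let $C_m$ be the space of chains $\sum P_\tau\cdot\tau$, where $\tau$ runs over simplices with $m$ vertices and $P_\tau\in\Psi_\tau$. The augmented simplicial boundary $\partial$ maps $C_m$ to $C_{m-1}$.

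**Lemma 2.** *For $0\le m<k$, every cycle in $C_m$ lies in $\partial C_{m+1}$.*

*Proof.* For $\xi\in\mathfrak l^*\setminus0$ let $\Sigma_\xi=\{\tau:\xi\notin\mathfrak p_\tau^\perp\}$. This is a subcomplex. Its underlying set is the complement in $S^{k-1}$ of the open convex cone
$$K_\xi=\{a:\chi(a)<0\text{ for all }\chi\text{ with }\xi|_{\mathfrak l_\chi}\neq0\}.$$
If $K_\xi$ is empty, then $\Sigma_\xi$ is the whole sphere. Otherwise pick $b\in K_\xi$. For nonzero $a\notin K_\xi$ and $t\in[0,1]$, the vector $(1-t)a-tb$ is nonzero and lies outside $K_\xi$, so $\Sigma_\xi$ is contractible. In both cases, $\Sigma_\xi$ has no reduced homology in dimension $m-1\le k-2$.

Let $z=\sum P_\tau\cdot\tau\in C_m$ be a cycle. Each $\xi$ has a conic neighbourhood $O_\xi$ that

* misses $\mathfrak p_\tau^\perp$ for all $\tau\in\Sigma_\xi$, and
* misses $\mathrm{WF}(P_\tau)$ for all $\tau\notin\Sigma_\xi$.

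The second condition can be met because $\tau\notin\Sigma_\xi$ means $\xi\in\mathfrak p_\tau^\perp$. Take a finite subcover $(O_{\xi_i})$ and operators $Q_i$ as in (P2).

Put $\mathcal E_i=\{P\in\Psi^0:\mathrm{WF}(P)\subset O_{\xi_i}\}$. Modulo $\Psi^{-\infty}$, the chain $Q_iz$ is a cycle on $\Sigma_{\xi_i}$ with coefficients in the vector space $\mathcal E_i/\Psi^{-\infty}$. So $Q_iz\equiv\partial y_i$ for a chain $y_i$ on $\Sigma_{\xi_i}$ with coefficients in $\mathcal E_i$. The first condition shows that $y_i\in C_{m+1}$.

Finally, $z-\sum\partial y_i$ is a cycle on the sphere with coefficients in $\Psi^{-\infty}$. Since $m<k$, it bounds a chain with such coefficients. ∎

### 2.4. The homotopy

Let $\Psi^0\otimes\Lambda\mathfrak a^*$ act on forms, the second factor by exterior multiplication. Define
$$\mathsf d(P\otimes\omega)=[d,P\otimes\omega]=\sum_i[X_i,P]\otimes e^i\wedge\omega.$$
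This operator acts on $C_m\otimes\Lambda\mathfrak a^*$, has square zero, and commutes with $\partial$. For $c=\sum P_\tau\cdot\tau\in C_m\otimes\Lambda^p\mathfrak a^*$ put $I(c)=\sum P_\tau I_\tau$. By (2),
$$[d,I(c)]=I(\mathsf dc)+(-1)^pI(\partial c).\tag{5}$$

Choose $c_m\in C_m\otimes\Lambda^{m-1}\mathfrak a^*$ successively for $m=1,\dots,k$ so that
$$\partial c_1=1\cdot\emptyset,\qquad\partial c_{m+1}=(-1)^{m+1}\mathsf dc_m.$$
Lemma 2 permits this, because $\partial\mathsf dc_m=\mathsf d\partial c_m=0$ at every step.

Put $h=\sum_{m=1}^kI(c_m)$. It has degree $-1$, and it satisfies the required bounds by (3). Summing (5) over $m$ telescopes to
$$dh+hd=1+I(\mathsf dc_k).$$
Now $\mathsf dc_k$ is a top-dimensional cycle on the sphere. So it equals $(\Theta\otimes e^1\wedge\dots\wedge e^k)\cdot[\Sigma]$ for a single operator $\Theta\in\bigcap_\tau\Psi_\tau$. By (4), $I(\mathsf dc_k)$ vanishes below degree $k$ and equals $\pm\Theta\Pi$ in degree $k$. Put $\mathcal P=-I(\mathsf dc_k)$. Its bounds also follow from (3).

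It remains to prove the equivalences. The implications (4)⇒(1)⇒(2) are clear. The functional $u\mapsto\langle\Pi u,f\rangle$ is an invariant distribution, so (2)⇒(3). An integrable positive definite function has nonnegative integral, so the Hermitian form $\langle\Pi u,v\rangle$ is positive semidefinite. By Cauchy–Schwarz, (3) gives $\Pi f=0$, and hence (4). Theorem A is proved. ∎

## 3. Proof of Corollary B

The constants form a direct summand, which contributes exactly the constant cocycles. Passing to a quotient by a compact group also selects a direct summand, by averaging. So it suffices to check (EM) on functions of mean zero, and to reduce $\mathbb Z^k$ to $\mathbb R^k$.

**Mixing.** A unitary representation of $G$ satisfies (EM) if no simple factor has almost invariant vectors [KM, §3]. This condition holds for $L^2_0(\Gamma\backslash G)$ (see [KeS]), which covers (S1). For (S2), (EM) follows from the exponential mixing theorem of Gorodnik and Spatzier [GS] and Sobolev embedding.

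For (S3), let $L=(G\times C)\ltimes\mathbb R^N$. The $\mathbb R^N$-invariant functions on our space are covered by (S1). Let $\mathcal H$ be the orthogonal complement of the $\mathbb R^N$-invariant vectors in $L^2((\Gamma\ltimes\mathbb Z^N)\backslash L)$. By the density assumption, $\mathcal H$ has no vectors fixed by $N_i=\operatorname{span}\mathfrak g_i\mathbb R^N$.

Suppose $G_i$ had almost invariant vectors in $\mathcal H$. Their spectral measures for $N_i$ would be almost invariant probability measures on $N_i^*\setminus0$. A limit of their projections would be a $G_i$-invariant probability measure on $\mathbb P(N_i^*)$. This contradicts Furstenberg's lemma, since $G_i$ fixes no line in $N_i^*$. So (EM) holds on $\mathcal H$. Apply Theorem A there and average over $C$.

**Discrete actions.** Suppose $\Lambda=\mathbb Z^k$ acts on $\mathcal H$ by unitaries $U_\lambda$ satisfying (EM), with $U_\lambda\pi(g)U_\lambda^{-1}=\pi(\alpha_\lambda g)$ for automorphisms $\alpha_\lambda$ of $L$. We may take $L$ connected and simply connected. The Zariski closure of $\alpha(\Lambda)$ in $\mathrm{Aut}(\mathfrak l)$ is abelian and has finitely many components. So the restriction of $\alpha$ to some finite-index subgroup $\Lambda'$ extends to $\mathbb R^k$.

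Let $\mathbb R^k\ltimes L$ act on the functions $\phi:\mathbb R^k\to\mathcal H$ with $\phi(t+\lambda)=U_\lambda \phi(t)$ for $\lambda\in\Lambda'$. Here $\mathbb R^k$ acts by translation, and $(g\phi)(t)=\pi(\alpha_tg)\phi(t)$. Integrating over a fundamental domain shows that this unitary representation satisfies (EM).

Its complex $\Omega^\bullet$ consists of the equivariant $V$-valued forms on $\mathbb R^k$. This is the complex of the suspension, and by de Rham's theorem it computes $H^\bullet(\Lambda',V)$. Restriction to a finite-index subgroup is injective on cohomology, so $H^n(\Lambda,V)=0$ for $n<k$.

In top degree, replace $f$ by the cohomologous average $f'$ of its translates over coset representatives of $\Lambda/\Lambda'$. The class of $f'$ corresponds to $\phi(t)=\sum_{\lambda\in\Lambda'}\psi(t-\lambda)U_\lambda f'$, where $\psi\in C_c^\infty(\mathbb R^k)$ has integral 1. Unfolding shows that $\sigma^2(\phi)$ is a positive multiple of $\sum_{\lambda\in\Lambda}\langle U_\lambda f,f\rangle$. So Theorem A gives the variance criterion. ∎

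## 4. Proof of Theorem C(a)

From now on $X=\Gamma\backslash G$ is compact, with invariant probability measure $\mu$, and $(gf)(x)=f(xg)$. We fix $f\in C^\infty(X)$ with *zero periods*, meaning zero integral over every compact $A$-orbit. By Corollary B, we must show that $\mu(f)=0$ and $\sigma^2(f)=0$. For this purpose we may conjugate $A$ and pass to finite covers. The statement on $X/M$ follows by averaging a solution over $M$.

We will use the following uniform spectral gap, a consequence of the Jacquet–Langlands correspondence and [GJ].

**(τ)** *On a connected congruence quotient of $\mathrm{SL}(2,\mathbb R)^k$ or $\mathrm{PSL}(2,\mathbb R)^k$ defined by a quaternion division algebra, every local factor of a nontrivial constituent of $L^2$ is either tempered or spherical with Laplace eigenvalue at least $3/16$.*

### 4.1. Passing to the limit

Suppose $\Gamma$ is contained in, and commensurated by, a dense subgroup $\mathcal Q\subset G$. Let $H\subset G$ be a closed subgroup in which $\Gamma\cap H$ is cocompact. For $q\in\mathcal Q$, let $\mu_q$ be the $H$-invariant probability measure on the compact orbit $\Gamma qH$. The next lemma is the Hecke averaging of Burger and Sarnak [BS].

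**Lemma 3.** *The measure $\mu$ is a weak\* limit of finite convex combinations of the $\mu_q$.*

*Proof.* Let $T_q\phi(\Gamma g)$ be the average of $\phi(\Gamma q'g)$ over the cosets $\Gamma q'\subset\Gamma q\Gamma$. The convex combinations of the $T_q$ form a semigroup $\mathcal T$ commuting with $G$. So for real $\phi\in C(X)$ the family $\mathcal T\phi$ is equicontinuous, and its closure is compact.

Choose $\psi$ in this closure with the least possible maximum $c$. Any average of finitely many $T_q\psi$ also has maximum $c$, so these functions attain $c$ at a common point. By compactness, one point $\Gamma g$ works for all $q$. Thus $\psi(\Gamma qg)=c$ for all $q\in\mathcal Q$, and $\psi\equiv c=\mu(\phi)$ by density.

Hence $\mu(\phi)$ is a limit of numbers $\mu_1(T\phi)$ with $T\in\mathcal T$. Each of these is a convex combination of the $\mu_q(\phi)$. The Hahn–Banach theorem finishes the proof. ∎

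Write $\mathbb E_j$ for a sequence of finite weighted averages over $q$ with $\mathbb E_j\mu_q\to\mu$. Assume $H\supset A$, and let $Y_q$ be the orbit $\Gamma qH$ or a finite cover of it.

**Lemma 4.** *Let $f_q^\flat$ be the projection of $f|_{Y_q}$ to some closed $A$-invariant subspace of $L^2(Y_q)$. Suppose that*

* (i) *$|\langle af_q^\flat,f_q^\flat\rangle|\le Ce^{-\delta|a|}$, uniformly in $q$;*
* (ii) *$\int_A\langle af^\flat_q,f^\flat_q\rangle\,da=0$ for every $q$;*
* (iii) *$\mathbb E_j\|f-f_q^\flat\|^2_{L^2(Y_q)}\to0$.*

*Then $\mu(f)=0$ and $\sigma^2(f)=0$.*

*Proof.* By (iii), $\mathbb E_j\langle af_q^\flat,f_q^\flat\rangle\to\langle af,f\rangle_X$ for each $a$. By (i) the limit tends to zero as $a\to\infty$, so $\mu(f)=0$. By (ii) and dominated convergence, $\sigma^2(f)=0$. ∎

### 4.2. Commuting subgroups of rank one

Let $G$ and $\Gamma$ be as in (a), and let $k\ge2$ be the real rank. By Margulis's arithmeticity theorem [Ma], we may assume that $G=\mathbf G(F_{v_0})$ and that $\Gamma$ has finite index $m$ in $\mathbf G(\mathcal O_F)$. Here $F$ is totally real, and $\mathbf G$ is simply connected, anisotropic over $F$, and compact at all real places other than $v_0$. The group $\mathcal Q=\mathbf G(F)$ is dense in $G$.

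The group $\mathbf G$ splits over a totally imaginary quadratic extension $E/F$. Indeed, for the listed types it is an inner form of a split group whose centre has order at most 2. Choose $E$ to kill the associated 2-torsion Brauer class. Over $E$, the form then comes from $H^1$ of the simply connected split group, which vanishes by the Hasse principle [PR, Ch. 6]. This is the only use of the assumption on the type.

Let $\mathbf B$ be a Borel subgroup over $E$. Its intersection with its Galois conjugate is defined over $F$ and contains a maximal $F$-torus $\mathbf T$ of $\mathbf G$. This torus is anisotropic and splits over $E$, so the Galois involution acts by $-1$ on its characters. Two things follow. The copy of $\mathrm{SL}_2$ attached to each pair of roots $\pm\beta$ is defined over $F$. And $\mathbf T(F_{v_0})$ is a compact Cartan subgroup of $G$.

Relative to a compact Cartan subgroup there exist $k$ strongly orthogonal noncompact roots [KW, §4]. They give commuting $F$-subgroups $\mathbf H_i\cong\mathrm{SL}_1(D_i)$, $1\le i\le k$, where each $D_i$ is a quaternion division algebra split at $v_0$ and at no other real place.

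Put $H_i=\mathbf H_i(F_{v_0})\cong\mathrm{SL}(2,\mathbb R)$ and $H=H_1\cdots H_k$. We may take $A=\prod A_i$, with $A_i$ the positive diagonal subgroup of $H_i$. For $q\in\mathcal Q$ put
$$Y_q=Y^1\times\dots\times Y^k,\qquad Y^i=\Gamma_i\backslash H_i,\qquad\Gamma_i=q^{-1}\Gamma q\cap H_i.$$
Each $\Gamma_i$ has index at most $m$ in a congruence subgroup $\Gamma_i^0$.

**Lemma 5.** *There is $\varepsilon_0>0$, depending only on $m$, such that $\Gamma_i\backslash\mathbb H^2$ has at most $m$ Laplace eigenvalues in $[0,\varepsilon_0)$, counted with multiplicity.*

*Proof.* For functions $u,u'$ on $Y^i$, let $\langle u,u'\rangle_y$ be the average of $u\bar u'$ over the fibre above $y\in\Gamma_i^0\backslash H_i$. Let $u$ be a unit vector in the span of the eigenfunctions in question. The function $\nu(y)=\langle u,u\rangle_y^{1/2}$ on $\Gamma_i^0\backslash\mathbb H^2$ satisfies $\|\nu\|_2=1$ and $\|\nabla\nu\|_2^2\le\varepsilon_0$. By (τ), $\|\nu-1\|_2=O(\sqrt{\varepsilon_0})$, and so $\|\nu^2-1\|_1=O(\sqrt{\varepsilon_0})$.

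Suppose there were $m+1$ orthonormal such eigenfunctions. By polarization, their Gram matrix on some fibre would be within $O_m(\sqrt{\varepsilon_0})$ of the identity. But this matrix has rank at most $m$, a contradiction for small $\varepsilon_0$. ∎

### 4.3. Checking the hypotheses of Lemma 4

Let $B_i$ be the projection of $L^2(Y^i)$ onto the sum of the irreducible representations generated by these eigenfunctions. There are at most $m$ of them, including the constants. Put $f_q^\flat=\prod_i(1-B_i)f|_{Y_q}$.

**(i)** The range of $1-B_i$ has a spectral gap depending only on $\varepsilon_0$, so it satisfies (EM) for $A_i$ with uniform constants. Apply this to the largest coordinate of $a$. The other coordinates preserve the $H_i$-Sobolev norms, and these norms of $f$ are bounded by a $C^r$ norm on $X$.

**(ii)** The function $f$ has zero integral over every product of closed orbits in $Y_q$. By the classical smooth Livšic theorem, an $A_i$-invariant distribution on $Y^i$ annihilates every smooth function with zero periods. Applying this one variable at a time gives
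$$(\mathcal D_1\otimes\dots\otimes\mathcal D_k)(f)=0$$
for all invariant distributions $\mathcal D_i$.

Taking the Haar measures gives $\mu_q(f)=0$, and hence $\mu(f)=0$. Taking $\mathcal D_i(\phi)=\int_{A_i}\langle a(1-B_i)\phi,u_i\rangle\,da$ gives $\int_A\langle af_q^\flat,u\rangle\,da=0$ for $u=u_1\otimes\dots\otimes u_k$. By linearity and continuity this holds for every smooth $u$, which proves (ii).

**(iii)** We have $\|f-f_q^\flat\|^2\le\sum_i\|B_if\|^2$. Fix $i$ and write $Y_q=Y^i\times Z$. Let $S_q:L^2(Y^i)\to L^2(Z)$ be the integral operator with kernel $f$.

The components of $f$ whose $\mathrm{SO}(2)$-weight in $H_i$ exceeds $R$ in absolute value have total norm $O(1/R)$, uniformly in $q$. The remaining weights span a subspace of dimension at most $m(2R+1)$ in the range of $B_i$. Hence
$$\|B_if\|^2\le m(2R+1)\|S_q\|^2+O(R^{-2}).$$
So it suffices to show that $\mathbb E_j\|S_q\|^4\to0$.

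We use the usual box-norm argument. Choose nontrivial elements $a\in A_i$ and $b\in A_{i'}$ with $i'\ne i$. For any integers $J,J'\geq1$, invariance of the measures and Cauchy–Schwarz give
$$\begin{aligned}\|S_q\|^4&\le\iint\Big|\int_Zf(y,z)\overline{f(y',z)}\,dz\Big|^2dy\,dy'\\&\le\frac1{J^2}\sum_{p,p'=1}^J\int_Z\Big|\int_{Y^i}b^pf\cdot\overline{b^{p'}f}\,dy\Big|^2dz\\&\le\frac1{J^2}\sum_{p,p'=1}^J\int_X\Big|\frac1{J'}\sum_{l=1}^{J'}a^l\big(b^pf\cdot\overline{b^{p'}f}\big)\Big|^2d\mu_q.\end{aligned}$$
The last integrand is a fixed continuous function on $X$. Apply $\mathbb E_j$ and let $j\to\infty$. Then let $J'\to\infty$, using the ergodicity of $a$ on $X$. We obtain
$$\limsup_j\mathbb E_j\|S_q\|^4\le \frac1{J^2}\sum_{p,p'=1}^J|\langle b^pf,b^{p'}f\rangle_X|^2.$$
The right side tends to 0 as $J\to\infty$, because $b$ is mixing and $\mu(f)=0$. This proves (iii), and Lemma 4 gives Theorem C(a). ∎

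## 5. Proof of Theorem C(b)

### 5.1. Reduction to $N=2$

By weak approximation, there is a three-dimensional rational subspace of signature $(2,1)$ at each of the $k$ indefinite places. Its special orthogonal group is $\mathbf P=D^\times/F^\times$ for a quaternion division algebra $D$ over the ground field $F$. We may assume that $H=\mathrm{PSL}(2,\mathbb R)^k$ contains $A$.

Take $\mathcal Q=\mathrm{SO}(\mathsf q)(F)\cap G$. Every orbit $\Gamma qH$ is a congruence quotient for $\mathbf P$. Suppose these quotients have the Livšic property. Then $f$ is a coboundary on each of them, and by (τ) Lemma 4 applies with $f^\flat_q=f$. So it remains to treat $N=2$.

### 5.2. Results on toric periods

Let $\pi=\otimes\pi_v$ be an infinite-dimensional automorphic representation of $\mathbf P(\mathbb A)$. Its $L$-functions and base changes are those of its Jacquet–Langlands transfer. Let $K\subset D$ be a quadratic field, put $\mathbf T=K^\times/F^\times$, and let $\chi$ be a character of $[\mathbf T]=\mathbf T(F)\backslash\mathbf T(\mathbb A)$. Put
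$$\alpha_v(\phi_v)=\int_{\mathbf T(F_v)}\langle t\phi_v,\phi_v\rangle\chi_v(t)\,dt.$$
We use four known results.

* **(W1)** (Waldspurger [W1]; [YZZ, §1.4].) We have $\big|\int_{[\mathbf T]}\phi\chi\big|^2=c\,L(\tfrac12,\pi_K\otimes\chi)\prod_v\alpha_v^\natural(\phi_v)$, as an identity of Hermitian forms on $\pi$. Here $c\ne0$, each $\alpha_v^\natural$ is a nonzero multiple of $\alpha_v$, and almost all factors equal 1.
* **(W2)** (Waldspurger, Tunnell, Saito; [YZZ, §1.4].) The form $\alpha_v$ is nonzero if and only if $\mathrm{Hom}_{\mathbf T(F_v)}(\pi_v\otimes\chi_v,\mathbb C)\ne0$. This holds if $K_v$ is split, or if $D_v$ is split and $\pi_v$ is a principal series. If it holds for every $v$, then $\epsilon(\frac12,\pi_K\otimes\chi)=1$.
* **(W3)** If $D_v$ is a nonarchimedean division algebra, then $\pi_v$ has a nonzero vector fixed by $K_v^\times$ for some quadratic field $K_v\subset D_v$. Indeed, the theta lift of $\pi_v$ to $\mathrm{Mp}_2$ is nonzero [W2]. So $\pi_v$ occurs in the functions on the trace-zero part of $D_v$, and hence in the functions on a single conjugacy class there.
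* **(FH)** (Friedberg–Hoffstein [FH, Theorem B].) Let $\pi'$ be a self-dual cuspidal representation of $\mathrm{GL}_2$ over a number field. Consider the quadratic characters $\eta$ with prescribed components at finitely many places. If one of them has $\epsilon(\frac12,\pi'\otimes\eta)=1$, then one of them has $L(\frac12,\pi'\otimes\eta)\ne0$.

### 5.3. Reduction to one representation

Let $C$ be the product of the compact archimedean factors of $\mathbf P$. Then $X$ is a component of $\mathbf P(F)\backslash\mathbf P(\mathbb A)/CU$ for an open compact subgroup $U\subset\mathbf P(\mathbb A_f)$. Extend $f$ by zero to the other components.

Let $\mathcal W$ be the space of smooth functions, of any level $U$, that have zero periods. Compactness of an $A$-orbit does not depend on the level, so $\mathcal W$ is stable under $\mathbf P(\mathbb A_f)$. At each level it is closed in $C^\infty$.

The spherical Hecke operators are bounded and self-adjoint on every Sobolev space. By the spectral theorem and strong multiplicity one, the projection onto an automorphic representation $\pi$ lies in the strong closure of the algebra they generate. So each component $f_\pi$ lies in $\mathcal W$.

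If $\pi$ is a character, then $f_\pi=0$, since a character is a nonzero constant on any compact orbit. In particular $\mu(f)=0$.

Otherwise write $f_\pi=\sum_j u_j\otimes w_j\in\pi_\infty\otimes\pi_f$, a finite sum with the $w_j$ orthonormal. Since $\pi_f$ is irreducible, $u_j\otimes\pi_f\subset\mathcal W$. The variance is additive over this orthogonal decomposition. So it suffices to prove
$$u\otimes\pi_f\subset\mathcal W\ \Longrightarrow\ \sigma^2(u)=0.$$

Let $\tilde A=A\times\{\pm1\}^k$ be the diagonal torus of $\mathrm{PGL}(2,\mathbb R)^k$. For a character $e=(e_v)$ of $\tilde A/A$, put $\alpha_e(u)=\int_{\tilde A}\langle tu,u\rangle e(t)\,dt$. Then $\sum_e\alpha_e(u)=2^k\sigma^2(u)$. Fix $e$ such that $\alpha_e$ is not identically zero on $\pi_\infty$. We must show that $\alpha_e(u)=0$.

### 5.4. A nonvanishing central value

All quadratic twists of $\pi$ might have root number $-1$. We therefore twist over a quadratic extension.

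Let $S$ be a finite set of places containing the archimedean ones and those where $D$ or $\pi$ ramifies. Choose a quadratic extension $K'/F$ that splits at every $v\in S$ and ramifies at some place outside $S$. The ramification ensures that $\pi_{K'}$ is cuspidal.

Consider quadratic characters $\eta$ of $K'$ whose components at the two places above $v\in S$ are:

* $(e_v,e_v)$, if $v$ is real and $D_v$ is split;
* $(1,1)$, if $v$ is finite and $D_v$ is split;
* $(1,\eta_{K_v/F_v})$, if $D_v$ is a division algebra. Here $K_v$ is given by (W3) for finite $v$, and $K_v=\mathbb C$ for real $v$, where $\pi_v$ is trivial.

Such characters exist by weak approximation.

For any such $\eta$, the Galois representation $\rho=\mathrm{Ind}_{K'}^F\eta$ takes values in $\mathrm O(2)$. Its determinant cuts out a quadratic field $K$ with the chosen completions at the ramified places of $D$. So $K$ embeds in $D$. Over $K$ the representation takes values in $\mathrm{SO}(2)$. Hence $\rho=\mathrm{Ind}_K^F\chi$ for a finite-order character $\chi$, and comparing determinants shows that $\chi$ is trivial on $\mathbb A_F^\times$. Thus
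$$L(s,\pi_K\otimes\chi)=L(s,\pi_{K'}\otimes\eta),$$
and the global root numbers agree.

By construction, $K_v$ is split and $\chi_v=e_v$ at the split real places of $D$, and $\chi_v=1$ at the other places of $S$. Outside $S$, $\pi_v$ is a principal series. So every $\alpha_v$ is nonzero, and (W2) shows that the root number is 1. By (FH) we can now choose $\eta$ so that $L(\frac12,\pi_K\otimes\chi)\ne0$.

Choose $g\in\mathrm{PGL}(2,\mathbb R)^k$ such that $g\tilde Ag^{-1}$ is the product of the groups $\mathbf T(F_v)$ over the split real places. The space $[\mathbf T]$ is compact and $\chi$ has finite order. So for each $w\in\pi_f$, the integral
$$\int_{[\mathbf T]}(u\otimes w)(tg)\chi(t)\,dt$$
is a finite linear combination of integrals of $u\otimes w$ over compact $A$-orbits. It therefore vanishes. Choose $w$ so that all the finite local factors in (W1) are nonzero. Then (W1) gives $\alpha_e(u)=0$, which proves Theorem C(b). ∎

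## 6. Proof of Theorem C(c)

For $n\geq 3$, no product of rank-one simple subgroups of $\mathrm{SL}(n,\mathbb R)$ has full rank. We induct on $n$ instead, using orbits of $\mathrm{SL}(n-1,\mathbb R)$ that close up quickly in the remaining direction of $A$. The case $n=2$ is the classical Livšic theorem, so let $n\geq3$.

We need the following theorem of Einsiedler, Lindenstrauss, Mohammadi and Wieser.

**Theorem** [ELMW, Theorem 1.1]. *Let $\mathbf H\subset\mathbf G'$ be simply connected semisimple anisotropic $F$-groups, with $\mathbf G'\subset\mathrm{SL}_N$ fixed, and let $g\in\mathbf G'(\mathbb A)$. The complexity of an $F$-subgroup $\mathbf M$ is $\prod_w\|g_w^{-1}\cdot\mathsf v_{\mathbf M}\|_w$, where $\mathsf v_{\mathbf M}$ spans the top exterior power of its Lie algebra. Let $R_0$ be the least complexity of a semisimple $\mathbf M$ with $\mathbf H\subset\mathbf M\subsetneq\mathbf G'$. Then, for $\phi$ of fixed level,*
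$$\Big|\int_{[\mathbf H]}\phi(xg)\,dx-\int_{[\mathbf G']}\phi\Big|\ll R_0^{-c}\|\phi\|_{C^1},$$
*where $c>0$ and the implied constant are independent of $\mathbf H$ and $g$.*

Write the Hermitian form as $(x,y)$, scaled to be positive at the definite places. Let $\mathbf G$ be its special unitary group and $v_0$ the split real place. Fix a real embedding of $E$ above $v_0$. We have $\Gamma=\mathbf G(F)\cap U$ with $U$ open and compact. Below, $c$ and $C$ denote positive constants independent of the parameters $m$ and $t$.

### 6.1. Orbits with a short period

The units of $E$ of relative norm 1 form a group of rank one. Fix such a unit $\epsilon>1$ that is congruent to 1 modulo a sufficiently divisible integer. For $m\geq1$ put
$$\ell=2nm\log\epsilon,\qquad b=\kappa\,\frac{\epsilon^{nm}-\epsilon^{-nm}}{\epsilon-\epsilon^{-1}}\in\mathcal O_F.$$
Here $\kappa$ is taken from a finite subset of $\mathcal O_F$, fixed before $\epsilon$, so as to make $b$ totally positive.

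The complex conjugates of $\epsilon$ lie on the unit circle and are not roots of unity. By Weyl's equidistribution theorem, we can let $m\to\infty$ through a sequence along which
$$|N_{E/\mathbb Q}\,b|\gg e^{\ell}.\tag{6}$$

By Hasse–Minkowski there is $v\in E^n$ with $(v,v)=b$. Let $p$ be the orthogonal projection onto $Ev$, and put
$$z(\lambda)=1+(\lambda-1)p,\qquad\mathbf H=\mathrm{SU}(v^\perp).$$

Since $n\ge3$, at each finite place $w$ of $F$ there are isotropic vectors $x_w,y_w$ with $(x_w,y_w)=1$. There is also $\vartheta_w\in E\otimes F_w$ of trace 1. Fix these independently of $m$, and integral for almost all $w$. The vector $v_w=x_w+\vartheta_wby_w$ satisfies $(v_w,v_w)=b$ and $(v_w,y_w)=1$.

By Witt's theorem there is $g\in\mathbf G(\mathbb A)$ with $g_w^{-1}v=v_w$ at all finite $w$, and with $g^{-1}pg=\mathrm{diag}(1,0,\dots,0)$ at $v_0$. Since $g_w^{-1}pg_w=b^{-1}(\,\cdot\,,v_w)v_w$, we have
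$$\|g^{-1}pg\|_{\mathfrak P}\asymp|b|_{\mathfrak P}^{-1}\tag{7}$$
for all primes $\mathfrak P$ of $E$, with equality outside a fixed finite set.

Let $Y\subset X$ be the image of $[\mathbf H]g$, with invariant measure $\mu_Y$. By strong approximation it is a single orbit of $H=\mathrm{SL}(n-1,\mathbb R)$, and the induction hypothesis applies to it. Write $A=A'\times\{s_t\}$, where $A'\subset H$ and $s_t=e^{-t/n}\mathrm{diag}(e^t,1,\dots,1)$.

The element $\gamma=\epsilon^{-2m}z(\epsilon^{2nm})\in\mathbf G(F)$ commutes with $\mathbf H$. The component of $g^{-1}\gamma g$ at $v_0$ is $s_\ell$. Its finite part lies in $U$, by (7) and the congruence condition on $\epsilon$. Hence **$s_\ell$ fixes $Y$ pointwise**.

### 6.2. Equidistribution up to half the period

**Lemma 6.** *For $|t|\le\ell/2$ and $\phi,\psi\in C^1(X)$,*
$$|\mu_Y(s_t\phi)-\mu(\phi)|\ll e^{-c\ell}\|\phi\|_{C^1},$$
$$|\mu_Y(s_t\phi\cdot\psi)-\mu(\phi)\mu(\psi)|\ll e^{-c|t|}\|\phi\|_{C^1}\|\psi\|_{C^1}.$$

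*Proof.* For the second bound, apply [ELMW] to the diagonal copy of $\mathbf H$ in $\mathbf G\times\mathbf G$ and the element $(gs_t,g)$. Let $\mathfrak m$ be the Lie algebra of a proper semisimple intermediate group, of complexity $R$. We must show that $R\gg e^{c|t|}$.

By compactness of $[\mathbf G]$, write $gs_t=\gamma_1k_1$ and $g=\gamma_2k_2$, with $\gamma_i\in\mathbf G(F)$ and $k_i$ in a fixed compact set. Then $R$ is comparable to the ordinary height of the subspace $(\gamma_1,\gamma_2)^{-1}\mathfrak m$.

The only semisimple subalgebras of $\mathfrak{sl}_n$ containing $\mathfrak{sl}_{n-1}$ are these two algebras themselves. So, by Goursat's lemma, there are two cases.

*Case 1: the $i$-th projection of $\mathfrak m$ is $\mathfrak h$.* The operator $p$ is the projection onto the common kernel of $\mathfrak h$ along the span of its images. It is thus obtained from $\mathfrak h$ by linear algebra, so $\gamma_i^{-1}p\gamma_i$ has height $\ll R^C$. By (6) and (7), $e^\ell\ll R^C$. The same argument, applied to $\mathbf H\subset\mathbf G$, proves the first bound of the lemma.

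*Case 2: $\mathfrak m=\{(\theta x,x)\}$, where $\theta$ is an $F$-automorphism of $\mathfrak g$ fixing $\mathfrak h$ pointwise.* The matrix entries of a linear map are among the Plücker coordinates of its graph. Hence
$$\prod_w\max\big(1,\|\mathrm{Ad}(gs_t)^{-1}\,\theta\,\mathrm{Ad}(g)\|_w\big)\ll R^C.\tag{8}$$

Suppose first that $\theta$ is inner. Then $\theta=\mathrm{Ad}\,z(\lambda)$ with $\lambda\bar\lambda=1$. The factor at $v_0$ in (8) gives
$$e^{|\log|\lambda|-t|}\ll R^C.$$
If $\lambda=1$, we are done.

If $\lambda\neq1$, use the finite places. A matrix $z$ with eigenvalue 1 satisfies $\|z\|\le\|z\|\|z^{-1}\|=\|\mathrm{Ad}\,z\|$. So (7) and (8) give $\prod_{\mathfrak P}|(\lambda-1)/b|_{\mathfrak P}\ll R^C$. By (6) and the product formula,
$$e^\ell\ll R^C|N_{E/\mathbb Q}(\lambda-1)|.\tag{9}$$
The real conjugates of $\lambda$ are $\lambda^{\pm1}$, and the others have modulus 1. So $|N_{E/\mathbb Q}(\lambda-1)|\ll e^{|\log|\lambda||}\ll R^Ce^{|t|}$. Since $|t|\le\ell/2$, we get $R\gg e^{c\ell}$.

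An outer $\theta$ can occur only for $n=3$. It is then defined by a bilinear form that is the direct sum of a symmetric form on $Ev$ and an alternating form on $v^\perp$. Hence $\theta^2=\mathrm{Ad}\,z(-1)$. The element $s_t$ does not affect the finite places, so the finite part of (8) also holds for $\theta^2$. Thus (9) holds with $\lambda=-1$, and again $R\gg e^{c\ell}$. ∎

### 6.3. The induction step

Let $\Phi$ be the restriction to $Y$ of $\int_{-\ell/2}^{\ell/2}s_tf\,dt$. Since $s_\ell$ fixes $Y$ pointwise, every compact $A'$-orbit in $Y$ sweeps out a compact $A$-orbit. So $\Phi$ has zero periods, and by induction it is an $A'$-coboundary. In particular $\mu_Y(\Phi)=0$. Letting $m\to\infty$ in Lemma 6 gives $\mu(f)=0$.

For $a\in A'$ put
$$\mathcal C_m(a,t)=\langle as_tf,f\rangle_Y-\mu_Y(s_tf)\,\overline{\mu_Y(f)}.$$
The representations $L_0^2(Y)$ of $H$ have a uniform spectral gap, by property (T) if $n\ge4$ and by (τ) if $n=3$. Since $s_t$ commutes with $H$, this gives $|\mathcal C_m(a,t)|\ll e^{-\delta|a|}$. As $\Phi$ is a coboundary,
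$$\int_{-\ell/2}^{\ell/2}\int_{A'}\mathcal C_m(a,t)\,da\,dt=0.$$

Lemma 6, applied to $af$ and $\bar f$, gives a second bound. Together they show that
$$|\mathcal C_m(a,t)|\ll\min\big(e^{-\delta|a|},\,e^{C|a|-c|t|}\big)\qquad(|t|\le\ell/2).$$
The right side is integrable on $A'\times\mathbb R$ and independent of $m$. Lemma 6 also shows that $\mathcal C_m(a,t)\to\langle as_tf,f\rangle_X$ pointwise. By dominated convergence, $\sigma^2(f)=0$. This completes the proof of Theorem C. ∎

## References

* [BS] M. Burger, P. Sarnak, *Ramanujan duals II*, Invent. Math. 106 (1991).
* [ELMW] M. Einsiedler, E. Lindenstrauss, A. Mohammadi, A. Wieser, *Effective equidistribution of semisimple adelic periods and representations of quadratic forms*, arXiv:2503.21068.
* [FH] S. Friedberg, J. Hoffstein, *Nonvanishing theorems for automorphic L-functions on GL(2)*, Ann. of Math. 142 (1995).
* [GGHW] Y. Guedes Bonthonneau, C. Guillarmou, J. Hilgert, T. Weich, *Ruelle–Taylor resonances of Anosov actions*, arXiv:2007.14275.
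* [GJ] S. Gelbart, H. Jacquet, *A relation between automorphic representations of GL(2) and GL(3)*, Ann. Sci. ÉNS 11 (1978).
* [GS] A. Gorodnik, R. Spatzier, *Mixing properties of commuting nilmanifold automorphisms*, Acta Math. 215 (2015).
* [Gu] C. Guillarmou, *Invariant distributions and X-ray transform for Anosov flows*, J. Differential Geom. 105 (2017).
* [Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.
* [KeS] D. Kelmer, P. Sarnak, *Strong spectral gaps for compact quotients of products of PSL(2,R)*, J. Eur. Math. Soc. 11 (2009).
* [KK1] A. Katok, S. Katok, *Higher cohomology for abelian groups of toral automorphisms*, Ergodic Theory Dynam. Systems 15 (1995).
* [KK2] A. Katok, S. Katok, *Higher cohomology for abelian groups of toral automorphisms II*, Ergodic Theory Dynam. Systems 25 (2005).
* [KM] D. Kleinbock, G. Margulis, *Logarithm laws for flows on homogeneous spaces*, Invent. Math. 138 (1999).
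* [KS1] A. Katok, R. Spatzier, *First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity*, Publ. Math. IHÉS 79 (1994).
* [KS2] A. Katok, R. Spatzier, *Subelliptic estimates of polynomial differential operators and applications to rigidity of abelian actions*, Math. Res. Lett. 1 (1994).
* [KW] A. Knapp, N. Wallach, *Szegö kernels associated with discrete series*, Invent. Math. 34 (1976).
* [Li] A. Livšic, *Cohomology of dynamical systems*, Math. USSR Izv. 6 (1972).
* [LMM] R. de la Llave, J. Marco, R. Moriyón, *Canonical perturbation theory of Anosov systems and regularity results for the Livšic cohomology equation*, Ann. of Math. 123 (1986).
* [Ma] G. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.
* [NV] P. Nelson, A. Venkatesh, *The orbit method and analysis of automorphic forms*, Acta Math. 226 (2021).
* [PR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.
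* [R1] F. Ramírez, *Higher cohomology for Anosov actions on certain homogeneous spaces*, J. Anal. Math. 121 (2013).
* [R2] F. Ramírez, *Invariant distributions and cohomology for geodesic flows and higher cohomology of higher-rank Anosov actions*, J. Funct. Anal. 265 (2013).
* [W1] J.-L. Waldspurger, *Sur les valeurs de certaines fonctions L automorphes en leur centre de symétrie*, Compositio Math. 54 (1985).
* [W2] J.-L. Waldspurger, *Correspondances de Shimura et quaternions*, Forum Math. 3 (1991).
* [YZZ] X. Yuan, S. Zhang, W. Zhang, *The Gross–Zagier Formula on Shimura Curves*, Ann. of Math. Studies 184, 2013.
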